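\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage[parfill]{parskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{problem}[theorem]{Problem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}

\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\fg}{\mathfrak g}
\newcommand{\sH}{\mathsf H}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\PSPACE}{\mathsf{PSPACE}}

\begin{document}

\title[Decomposition of translated simple modules]
{Decomposition of translated simple modules in category $\mathcal O$ is PSPACE-complete}
\author{Claude}
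\date{Autonomous unpublished manuscript}

\begin{abstract}
From a Boolean formula we construct, in polynomial time, a translated simple module in category $\cO$ for $\mathfrak{sl}_n$ whose indecomposable summands correspond to the connected components of the set of solutions of the formula. We deduce that it is $\PSPACE$-complete to decide whether a translated simple module is indecomposable. The same is true for Kostant's problem at a prescribed graded composition factor. Hence, unless the counting hierarchy collapses, Kazhdan-Lusztig combinatorics cannot provide a formula for the decomposition of a translated simple module, for its graded top, or for the graded character of the bimodule in Kostant's problem. We also show, in all types, that the degree zero endomorphism algebra of a translated simple module is semi-simple.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

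\section{Introduction, motivation and statement of the results}

\subsection{Setup}
Let $\fg$ be a semi-simple complex Lie algebra with Weyl group $W$ and let $\cO_0$ be the principal block of its category $\cO$. We use the notation of \cite{KMM}. For $w\in W$, we thus have the simple module $L_w$, its projective cover $P_w$, and the indecomposable projective functor $\theta_w$ with $\theta_wP_e\cong P_w$, see \cite{BG}. All these have standard graded lifts. The shift of grading is written $\langle 1\rangle$, and $\hom$ stands for morphisms of degree zero. We denote by $p_{x,y}$ the Kazhdan-Lusztig polynomials, by $h_{x,y,z}$ the structure constants of the Kazhdan-Lusztig basis, and by $\mathbf a$ Lusztig's function.

For $x,y\in W$ and $i\in\mathbb Z$, consider the following properties.
\begin{itemize}
\item $\mathbf{KM}(x,y)$: the module $\theta_xL_y$ has at most one indecomposable summand.
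\item $\mathbf{KMM}(x,y)$: we have $\dim\hom(\theta_xL_y,L_y\langle\mathbf a(x)\rangle)\leq 1$.
\item $\mathbf K(x,y,i)$: the evaluation $\hom(\theta_x,\theta_e\langle i\rangle)\to\hom(\theta_xL_y,L_y\langle i\rangle)$ is onto.
\end{itemize}
The first two are taken from \cite[Section~2]{KMM}. The third is a local form of \emph{Kostant's problem} \cite{Jo}, which asks whether $U(\fg)$ surjects onto the bimodule $\mathscr L(L_y,L_y)$ of adjointly finite linear endomorphisms of $L_y$. The spaces $\hom(\theta_xL_y,L_y\langle i\rangle)$ give the graded composition multiplicities of this bimodule, see \cite[Proposition~7.1]{KMM} and \cite[\S~3.4]{KoM}. So $\mathbf K(x,y,i)$ says that the graded simple bimodule labelled by $(x,i)$ does not occur in the cokernel of $U(\fg)\to\mathscr L(L_y,L_y)$.

In statements about algorithms, $\fg=\mathfrak{sl}_n$ and elements of $W=S_n$ are given in one-line notation.

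\subsection{Motivation}
Our starting point is the following problem.

\begin{problem}[{\cite[Problem~2.1]{KMM}}]\label{prob}
For which $x$ and $y$ does $\mathbf{KM}(x,y)$ hold?
\end{problem}

Kildetoft and Mazorchuk \cite{KiM} conjectured that it always holds in type $A$. This was checked for $n\leq 6$ in \cite{CMZ} and for $n=7$ in \cite{CM1}. For some infinite families, see \cite{CM2} and \cite[\S~4.3]{KoM}. If Kostant's problem has a positive answer for $L_y$, then $\mathbf{KM}(x,y)$ holds for all $x$, by \cite[Proposition~8.14]{KMM}.

Behind Problem~\ref{prob} stands a more general question: how much of the structure of translated simple modules is governed by Kazhdan-Lusztig combinatorics? Their graded characters are given by the $h_{x,y,z}$. Ko, Mazorchuk and Mr{\dj}en \cite{KMM} express their projective dimensions in the same terms, and also their decompositions when $x$ and $y$ lie in one two-sided cell. It is natural to look for such formulas for the decomposition in general, for the top of $\theta_xL_y$, and for the character of $\mathscr L(L_y,L_y)$. We show that, under a standard assumption of complexity theory, they do not exist.

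\subsection{Description of the results}
Let $\varphi$ be a Boolean formula in conjunctive normal form. Its \emph{solution graph} has as vertices the assignments satisfying $\varphi$, two of them being adjacent if they differ in one variable. Let $c(\varphi)$ be the number of connected components of this graph. Our first main result, proved in Section~\ref{sA}, is:

\begin{thmx}\label{A}
There is a polynomial time algorithm which, given $\varphi$, outputs $n$ and $x,y\in S_n$ such that $\theta_xL_y$ is a direct sum of exactly $c(\varphi)$ pairwise non-isomorphic indecomposable modules.
\end{thmx}

In particular, the conjecture of \cite{KiM} fails, as one sees from $\varphi=(z_1\vee z_2)\wedge(\neg z_1\vee\neg z_2)$. The point of Theorem~\ref{A} is that the decomposition of $\theta_xL_y$ depends on connectivity of a graph of exponential size.

The next result, proved in Section~\ref{sB}, provides converses to \cite[Corollary~5.2 and Proposition~5.4]{KMM}.

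\begin{thmx}\label{B}
For any $\fg$ and any $x,y\in W$, the algebra $\hom(\theta_xL_y,\theta_xL_y)$ is semi-simple. If $W=S_n$ and $d$ is the involution in the right cell of $x$, then $\mathbf{KM}(x,y)$, $\mathbf{KMM}(d,y)$ and $\mathbf K(d,y,\mathbf a(d))$ are equivalent.
\end{thmx}

This allows us to determine the exact complexity of Problem~\ref{prob}.

\begin{thmx}\label{C}
Given $x,y\in S_n$, it is $\PSPACE$-complete to decide $\mathbf{KM}(x,y)$. Given $y\in S_n$ and an involution $d\in S_n$, it is $\PSPACE$-complete to decide $\mathbf{KMM}(d,y)$ and to decide $\mathbf K(d,y,\mathbf a(d))$.
\end{thmx}

By a \emph{Kazhdan-Lusztig formula} we mean an expression, the same for all $n$, built from the coefficients of the $p_{x,y}$ and the $h_{x,y,z}$ by means of polynomial time computable functions and of sums, maxima and quantifiers over $S_n$ or over degrees. The formula for the projective dimension in \cite{KMM} and the combinatorial conditions in K{\aa}hrstr{\"o}m's conjecture \cite[Conjecture~1.2]{KMM} are of this kind. Let $\mathsf{CH}\subset\PSPACE$ be the counting hierarchy \cite{Wa}. It is expected to be strictly smaller than $\PSPACE$, since otherwise it collapses to a finite level.

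\begin{corollary}\label{D}
Unless $\mathsf{CH}=\PSPACE$, there is no Kazhdan-Lusztig formula for any of the following:
\begin{enumerate}
\item the number of indecomposable summands of $\theta_xL_y$;
\item the graded multiplicities in the top of $\theta_xL_y$;
\item the graded composition multiplicities of $\mathscr L(L_y,L_y)$, or of its quotient by the image of $U(\fg)$;
\item the graded composition multiplicities of the homology of the derived twisting functor for the longest element, evaluated at a simple module.
\end{enumerate}
\end{corollary}

We do not solve Kostant's problem itself. It is the conjunction of $\mathbf K(x,y,i)$ over all $x$ and $i$, and this conjunction may well be easier than its terms. Nor do we settle the question left open in \cite{KoM}.

Theorem~\ref{A} is proved using degenerate affine Hecke algebras. We first restrict a suitable simple module so as to obtain a module whose composition factors are labelled by the faces of a cube. A second restriction kills exactly the faces which are not contained in the set of solutions, and what remains falls apart into components. We return to $\cO$ using the functor of Arakawa and Suzuki \cite{AS}, much as in the Schur-Weyl duality of Brundan and Kleshchev \cite{BK2}. The input from complexity theory is the theorem of Gopalan, Kolaitis, Maneva and Papadimitriou \cite{GKMP} on solution graphs. Theorem~\ref{B} is the classical argument that a polarization implies semi-simplicity, applied to the relative Hodge theory of Elias and Williamson \cite{EW}.

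\section{Degenerate affine Hecke algebras}\label{sH}

\subsection{Restriction functors}
Fix $m\geq 2$, write $[a,b]$ for intervals of integers, and let $\alpha_i\in\mathbb Z^m$ be the difference of the $i$-th and the $(i+1)$-st standard basis vectors. Let $\sH_l$ be the degenerate affine Hecke algebra over $\mathbb C$, generated by $S_l$ and commuting elements $u_1,\dots,u_l$. All $\sH_l$-modules are assumed to be finite dimensional, with the eigenvalues of the $u_a$ lying in $[1,m-1]$. A simple module with a joint eigenvalue $(i_1,\dots,i_l)$ has \emph{content} $\alpha_{i_1}+\dots+\alpha_{i_l}$. We write $M\circ M'$ for the module induced from $M\boxtimes M'$.

For a simple $\sH_k$-module $B$, choose a primitive idempotent $\iota_B$ in the completion of $\sH_k$ at the central character of $B$ such that $\iota_BB\neq0$. Letting $\sH_k$ act on an $\sH_l$-module $M$ through $\sH_{l-k}\otimes\sH_k\subset\sH_l$, we obtain an exact functor $E_B:M\mapsto\iota_BM$ to $\sH_{l-k}$-modules (zero if $k>l$). Decomposing $\iota_{B'}\otimes\iota_{B''}$ into primitive idempotents gives
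\begin{equation}\label{comp}
E_{B'}E_{B''}\cong\bigoplus_B E_B^{\oplus[\Res B:B'\boxtimes B'']}.
\end{equation}
There is a unique simple module $L(i^k)$ of content $k\alpha_i$. It equals $L(i)^{\circ k}$ and has dimension $k!$. Put $e_i^{(k)}=E_{L(i^k)}$ and $e_i=e_i^{(1)}$, so that $e_i^k$ is a direct sum of $k!$ copies of $e_i^{(k)}$. Let $\eps_i(M)$ be the largest $k$ with $e_i^kM\neq0$. Using the first variables in place of the last ones, we define $e_i^*$, $e_i^{*(k)}$ and $\eps_i^*$.

The following facts, in which $S$ is simple, can be found in \cite[Chapters~4--6]{Kl}. The first two have obvious starred versions.
\begin{enumerate}[(H1)]
\item If $e_iS\neq0$, then it is self-dual with simple top and socle $\tilde e_iS$. We have $\eps_i(\tilde e_iS)=\eps_i(S)-1$, and the composition factors not isomorphic to $\tilde e_iS$ have smaller $\eps_i$. The top $\tilde f_iS$ of $S\circ L(i)$ is simple, and $\tilde f_i$ is inverse to $\tilde e_i$.
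\item If $k=\eps_i(S)$, then $e_i^{(k)}S\cong\tilde e_i^kS$. The module $(\tilde e_i^kS)\circ L(i^k)$ has top $S$, and its radical has $\eps_i<k$.
\item If $A,A'\subset[1,m-1]$ are at distance at least $2$, then induction is fully faithful on $\sH_k\otimes\sH_l$-modules whose eigenvalues lie in $A$ and $A'$, respectively, and it preserves simplicity.
\end{enumerate}
Simple modules are labelled by multisegments, on which $\tilde e_i,\tilde f_i,\tilde e_i^*,\tilde f_i^*$ act by explicit signature rules, see \cite{Va}. These rules take polynomial time. To \emph{compute} a simple module means to compute its multisegment.

\subsection{Minors}
Let $\mathsf N$ be the group of upper unitriangular $m\times m$ matrices. With induction and restriction, the Grothendieck group of our modules is isomorphic to the bialgebra $\mathbb Z[\mathsf N]$. This is due to Zelevinsky, see \cite[\S~2]{LNT}, and \cite{Lu} for the passage to the degenerate case. Denote by $[I|K]\in\mathbb Z[\mathsf N]$ the minor with rows $I$ and columns $K$. Its coproduct is
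\begin{equation}\label{cop}
[I|K]\mapsto\sum_{K'}[I|K']\otimes[K'|K].
\end{equation}
The \emph{height} of $[I|K]$ at $t$ is $|I\cap[1,t]|-|K\cap[1,t]|$. A minor is non-zero if and only if all its heights are non-negative.

For $a<b$, let $\partial_{a,b}$ be the derivation of $\mathbb Z[\mathsf N]$ which replaces column $b$ by column $a$. It sends $[I|K]$ to $\pm[I|(K\setminus b)\cup a]$ if $b\in K$ and $a\notin K$, and to zero otherwise. The functor $e_i$ acts as $\partial_{i,i+1}$, while $e_i^*$ acts as the derivation which replaces row $i$ by row $i+1$. For $0\neq f\in\mathbb Z[\mathsf N]$, let $\eps_i(f)$ be the largest $k$ with $\partial_{i,i+1}^kf\neq0$. Then $\eps_i([M])=\eps_i(M)$ and $\eps_i(fg)=\eps_i(f)+\eps_i(g)$.

\subsection{Cyclotomic quotients}\label{sscyc}
Fix $1\leq k_1\leq\dots\leq k_\ell<m$. A \emph{tuple} is a sequence $\mathbf K=(K_1,\dots,K_\ell)$ of subsets of $[1,m]$ with $|K_p|=k_p$. Its \emph{weight} $\nu\in\mathbb Z^m$ is given by $\nu_t=|\{p:t\in K_p\}|$. It is \emph{nested} if $K_1\subset\dots\subset K_\ell$. Put $[\mathbf I|\mathbf K]=\prod_p[I_p|K_p]$. Let $\mathbf O$ be the tuple of the intervals $[1,k_p]$ and $\Lambda$ its weight.

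Let $\cC$ be the category of modules killed by $\prod_p(u_1-k_p)$ and $\cC_\nu$ its summand of content $\Lambda-\nu$. It categorifies the simple $\mathfrak{gl}_m$-module of highest weight $\Lambda$. We need the following, see \cite[Chapters~7--9]{Kl} and \cite[Sections~5 and~6]{CR}.
\begin{enumerate}[(C1)]
\item On $\cC$, the functor $e_i$ has a biadjoint $f_i$, which commutes with $e_j$ for $j\neq i$. For $S$ simple, the composition factors of $f_iS$ not isomorphic to $\tilde f_iS$ have $\eps_i\leq\eps_i(S)$.
\item The rational Grothendieck group of $\cC_\nu$ is the span of the $[\mathbf O|\mathbf K]$ with $\mathbf K$ of weight $\nu$. A projective object of $\cC$ is determined by its class in this group.
\item If $\cC_{\nu-\alpha_t}=0$ and $k=\nu_{t+1}-\nu_t\geq0$, then $e_t^{(k)}:\cC_\nu\to\cC_{\nu+k\alpha_t}$ is an equivalence.
\end{enumerate}

\subsection{Moving columns and rows}
The \emph{level sets} of a weight $\nu$ are the sets $\{t:\nu_t\geq q\}$. Call $\nu$ \emph{rigid} if there is a tuple of weight $\nu$ each of whose members is comparable, under inclusion, with each level set of $\nu$.

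\begin{lemma}\label{columns}
Let $\nu$ be rigid.
\begin{enumerate}
\item Each member of each tuple of weight $\nu$ is comparable with each level set.
\item Let $\sigma\in S_m$ be the shortest permutation for which $\sigma\nu$ is weakly decreasing. There is an equivalence $\cC_\nu\to\cC_{\sigma\nu}$, composed of functors $e_t^{(k)}$, which sends $[\mathbf O|\mathbf K]$ to $[\mathbf O|\sigma\mathbf K]$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a level set $T$, the number $\sum_p|K_p\cap T|=\sum_{t\in T}\nu_t$ depends only on $\nu$. It equals $\sum_p\min(k_p,|T|)$ exactly when all $K_p$ are comparable with $T$. This proves (1).

Let $k=\nu_{t+1}-\nu_t>0$. By (1), no member of a tuple of weight $\nu$ contains $t$ but not $t+1$. Hence exactly $k$ members contain $t+1$ but not $t$, and $e_t^{(k)}$ acts on $[\mathbf O|\mathbf K]$ by interchanging the columns $t$ and $t+1$. A tuple of weight $\nu-\alpha_t$ would have a member containing $t+1$ but not $t$, and replacing there $t+1$ by $t$ would contradict what we just said. So $\cC_{\nu-\alpha_t}=0$ and (C3) applies. As permutations of a rigid weight are rigid, (2) follows by induction.
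\end{proof}

\begin{lemma}\label{rows}
For a nested tuple $\mathbf I$, there is a composition $R_{\mathbf I}$ of functors $e_t^{*(k)}$ with the following properties.
\begin{enumerate}
\item It sends $[\mathbf O|\mathbf K]$ to $[\mathbf I|\mathbf K]$ and commutes with all $E_B$.
\item The simple objects of $\cC$ which it does not kill are sent to pairwise non-isomorphic simple modules.
\item A non-split extension of two such non-isomorphic objects remains non-split.
\end{enumerate}
\end{lemma}

\begin{proof}
We can pass from $\mathbf O$ to $\mathbf I$ by transpositions $(t,t+1)$, each applied to a nested tuple $\mathbf I'$ whose weight $\nu$ has $k=\nu_t-\nu_{t+1}>0$. Exactly $k$ members of $\mathbf I'$ contain $t$ but not $t+1$. Thus $e_t^{*(k)}$ interchanges the rows $t$ and $t+1$ in $[\mathbf I'|\mathbf K]$, while $e_t^{*(k+1)}$ kills $[\mathbf I'|\mathbf K]$. Let $R_{\mathbf I}$ be the composition of these functors $e_t^{*(k)}$. Then (1) is clear. By (C2), at each step our modules have $\eps_t^*\leq k$, so (2) follows from (H1) and (H2).

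For (3), let $M$ have a simple submodule $S'$ with simple quotient $S\not\cong S'$, where $\eps_t^*(S)=\eps_t^*(S')=k$. Suppose that $e_t^{*(k)}M$ splits. Then the summand of $\Res M$ on which $\sH_k$ has content $k\alpha_t$ is semi-simple over the second tensor factor. Its isotypic components are $\sH_k$-stable, so $L(t^k)\boxtimes(\tilde e_t^*)^kS$ is a submodule. We get a non-zero map $L(t^k)\circ(\tilde e_t^*)^kS\to M$. By (H2), its image is isomorphic to $S$, so $M$ splits.
\end{proof}

The modules in the next statement are well known as determinantial modules.

\begin{corollary}\label{nested}
If $\mathbf I$ and $\mathbf J$ are nested and $[\mathbf I|\mathbf J]\neq0$, then $[\mathbf I|\mathbf J]$ is the class of a simple module $S(\mathbf I,\mathbf J)$, computable in time polynomial in $m$ and $\ell$. The module $S(\mathbf O,\mathbf J)$ is projective in $\cC$.
\end{corollary}

\begin{proof}
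The weight of $\mathbf J$ is rigid. Lemma~\ref{columns} identifies the corresponding summand of $\cC$ with $\cC_\Lambda$, the category of vector spaces, and sends $[\mathbf O|\mathbf J]$ to $1$. So $[\mathbf O|\mathbf J]$ is the class of a simple projective object. Now apply Lemma~\ref{rows}. The result is obtained from the trivial $\sH_0$-module by an explicit sequence of operators $\tilde f_t$ and $\tilde e_t^*$ of polynomial length.
\end{proof}

\section{From Hecke algebras to category $\cO$}

In this section we prove:

\begin{proposition}\label{transfer}
Given a simple $\sH_l$-module $X$ and a simple $\sH_k$-module $B$, with $k\geq1$, one can compute $n$ and $x,y\in S_n$, in time polynomial in $m+l+k$, such that the multiplicities of the indecomposable summands of $\theta_xL_y$ are the same as those of $E_BX$.
\end{proposition}

\subsection{The Arakawa-Suzuki functor}
Consider the blocks of $\cO$ for $\fg=\mathfrak{gl}_n$ in which the highest weights, shifted by $(0,-1,\dots,1-n)$, have all entries in $[1,m]$. They are indexed by the $\mu\in\mathbb Z_{\geq0}^m$ with sum $n$, where $\mu_t$ is the number of entries equal to $t$. Let $V=\mathbb C^n$. The summands $\mathsf F_i:\cO_\mu\to\cO_{\mu-\alpha_i}$ of $-\otimes V$ and their biadjoints $\mathsf E_i$ define a categorical action of $\mathfrak{sl}_m$, see \cite[\S~7.4]{CR}. In particular, $\sH_l$ acts on $\mathsf F^l$, where $\mathsf F=\bigoplus_{i<m}\mathsf F_i$. We have $\mathsf E_i\mathsf F_j\cong\mathsf F_j\mathsf E_i$ for $i\neq j$. On each block, $\mathsf E_i\mathsf F_i$ and $\mathsf F_i\mathsf E_i$ differ by copies of the identity.

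If $L\in\cO_\mu$ is simple and $\mu_i>\mu_{i+1}$, then $\mathsf F_iL$ has simple top and socle $\tilde f_iL$, whose highest weight is given by the signature rule, see \cite[Chapter~4]{BK1}. Let $\lambda$ be weakly decreasing, $M_\lambda$ the projective Verma module in $\cO_\lambda$ and $L_\lambda$ its top. The same rule gives $\mathsf E_iL_\lambda=0$ for all $i\in[1,m-1]$. Put
\[
\mathbb V_\lambda=\bigoplus_l\Hom_\cO(\mathsf F^lM_\lambda,-).
\]
This is an exact functor to modules over the $\sH_l$. Here we identify left and right modules by the anti-automorphism fixing the generators. Let $\mathsf F_B$ be the summand of $\mathsf F^k$ cut out by $\iota_B$ and $\mathsf E_B$ its adjoint. These are projective functors and, by adjunction,
\begin{equation}\label{inter}
\mathbb V_\lambda\mathsf E_B\cong E_B\mathbb V_\lambda.
\end{equation}

\begin{lemma}\label{onto}
The map $\sH_l\to\End(\mathsf F^lM_\lambda)$ is onto. Consequently, $\mathbb V_\lambda$ sends simple modules to simple modules or zero, and $\End(M)\cong\End(\mathbb V_\lambda M)$ whenever $\mathbb V_\lambda$ kills no simple submodule and no simple quotient of $M$.
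\end{lemma}

\begin{proof}
Kostant's problem has a positive answer for $M_\lambda$, see \cite[\S~6.9]{Ja}. So $(U(\fg)\otimes\End V^{\otimes l})^{\fg}$ surjects onto $\End(M_\lambda\otimes V^{\otimes l})$. The associated graded of the former is the algebra of equivariant polynomial maps $\fg\to\End V^{\otimes l}$. By the first fundamental theorem of invariant theory, it is generated by invariant functions, by $S_l$, and by $g\mapsto g\otimes1\otimes\dots\otimes1$, which is the symbol of $u_1$. Since the center of $U(\fg)$ acts on $M_\lambda$ by scalars, the first claim follows. The others are standard properties of the functor $\Hom(P,-)$ to $\End(P)$-modules, for $P$ projective.
\end{proof}

\subsection{Translation out of walls}
Let $T^{\rm on}_\mu$ be the translation functor from the principal block to $\cO_\mu$ and $T^{\rm out}_\mu$ its biadjoint. By \cite{BG}, $T^{\rm on}_\mu T^{\rm out}_\mu$ is a direct sum of copies of the identity.

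\begin{lemma}\label{out}
The functor $T^{\rm out}_\mu$ sends non-isomorphic indecomposable modules to non-isomorphic indecomposable modules.
\end{lemma}

\begin{proof}
Write $T=T_\mu^{\rm out}$. By adjunction, the inclusions of the summands of $T^{\rm on}_\mu T$ give elements $\eta_a\in\End(T)$, and every endomorphism of $TM$ has the form $\sum_a(\eta_a)_M\circ T(\psi_a)$ with $\psi_a\in\End(M)$. So $\End(TM)$ is a quotient of $\End(T)\otimes\End(M)$. This algebra is local if $M$ is indecomposable, since $T$ is indecomposable. Finally, $T^{\rm on}_\mu TM$ determines $M$.
\end{proof}

\subsection{Proof of Proposition~\ref{transfer}}
Put $\lambda_t=5(l+k)(m+1-t)$ and $n=\sum_t\lambda_t$. Write $X$ as $\tilde f_{i_l}\cdots\tilde f_{i_1}$ applied to the trivial $\sH_0$-module and set $\hat X=\tilde f_{i_l}\cdots\tilde f_{i_1}L_\lambda$. This is defined, since all weights met on the way are strictly decreasing. The module $\hat X$ is both a submodule and a quotient of $\mathsf F^lL_\lambda$. In particular, $\mathbb V_\lambda\hat X$ is non-zero, hence simple. By induction on $l$ and \eqref{inter}, the module $e_{i_l}\mathbb V_\lambda\hat X$ contains $\tilde e_{i_l}X$. Therefore $\mathbb V_\lambda\hat X\cong X$.

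The module $\mathsf E_B\hat X$ is a submodule and a quotient of $\mathsf E_B\mathsf F^lL_\lambda$. By the commutation relations and $\mathsf E_iL_\lambda=0$, the latter is a summand of a direct sum of copies of $\mathsf F^{l-k}L_\lambda$ (zero if $k>l$). This last module is a self-dual quotient of $\mathsf F^{l-k}M_\lambda$, so $\mathbb V_\lambda$ kills nothing in its top or socle. Lemma~\ref{onto} and \eqref{inter} give
\begin{equation}\label{endiso}
\End(\mathsf E_B\hat X)\cong\End(E_BX).
\end{equation}

Let $\hat X\in\cO_\mu$ and let $\lambda'$ be the sum of $\mu$ and the content of $B$. The entries of $\lambda'$ are positive and $\lambda'_t-\lambda'_{t+1}>2k$. As above, we find a simple $\hat B\in\cO_\mu$ with $\mathbb V_{\lambda'}\hat B\cong B$. Then $\Hom(\mathsf F_BM_{\lambda'},\hat B)\neq0$. As $\iota_B$ is primitive, Lemma~\ref{onto} shows that $\mathsf F_BM_{\lambda'}$ is indecomposable. So it is the projective cover of $\hat B$.

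Let $y,z\in S_n$ be such that $T_\mu^{\rm on}L_y\cong\hat X$ and $T_\mu^{\rm on}L_z\cong\hat B$. They are the longest coset representatives given by the highest weights of $\hat X$ and $\hat B$, so they are computable in polynomial time. The projective functor $T_\mu^{\rm out}\mathsf F_BT_{\lambda'}^{\rm on}$ sends $P_e$ to $P_z$, hence is isomorphic to $\theta_z$. Taking adjoints and putting $x=z^{-1}$, we get
\[
\theta_xL_y\cong T_{\lambda'}^{\rm out}\mathsf E_BT_\mu^{\rm on}L_y\cong T_{\lambda'}^{\rm out}\mathsf E_B\hat X.
\]
The claim follows from \eqref{endiso} and Lemma~\ref{out}.\qed

\section{The simple module attached to a formula}

\subsection{Monotone formulas}\label{ssmon}
A \emph{face} of the cube $\{0,1\}^r$ is a word $F\in\{0,1,*\}^r$, viewed as the set of vertices obtained by specializing the stars. Suppose that no clause of $\varphi$ contains a variable together with its negation, as we may. Then $F$ consists of solutions if and only if each clause has a literal made true by a fixed coordinate of $F$. We call such faces \emph{good}.

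A clause is \emph{positive} if it has no negations and \emph{negative} if all its literals are negated. A formula is \emph{monotone} if each of its clauses is positive or negative. It suffices to prove Theorem~\ref{A} for monotone formulas. Indeed, replace each literal $\neg z_j$ of $\varphi$ by a new variable $z_j'$ and add the clauses $\neg z_j\vee\neg z_j'$, for all $j$. The solutions of the new formula are the good faces of the old one, with $(z_j,z_j')=(0,0)$ standing for a star. Two of them are adjacent when one is a facet of the other. So the number of components does not change.

From now on, $\varphi$ is monotone in $r\geq1$ variables. We write $j\in C$ if the clause $C$ involves $z_j$, and $|C|$ for the number of such $j$.

\subsection{Two nested tuples}
Put $\ell=2r$. A word of length $m$ whose letters are pairs $(a_t,b_t)\in[1,2r+1]^2$ defines the nested sequences
\[
I_p=\{t:a_t\leq p\},\qquad J_p=\{t:b_t\leq p\},\qquad p\in[1,2r].
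\]
Let $h_p(t)=|I_p\cap[1,t]|-|J_p\cap[1,t]|$. For $j\in[1,r]$, we use the letters in the following table. Each changes $(h_{2j-1},h_{2j})$ as shown in the last row and changes no other $h_p$.
{\small
\[
\begin{array}{c|c|c|c}
\mathsf U_j&\mathsf D_j&\mathsf S_j&\mathsf S_j'\\ \hline
(2j-1,2j+1)&(2j+1,2j-1)&(2j,2j+1)&(2j,2j-1)\\
(1,1)&(-1,-1)&(0,1)&(-1,0)
\end{array}
\]
\[
\begin{array}{c|c|c|c}
\mathsf P_{j,1}&\mathsf P_{j,2}&\mathsf P_{j,3}&\mathsf P_{j,4}\\ \hline
(2j-1,2j)&(2j+1,2j+1)&(2j-1,2j-1)&(2j+1,2j)\\
(1,0)&(0,0)&(0,0)&(0,-1)
\end{array}
\]}
For a clause $C$, put $\mathsf W_C=\big(\prod_{j\in C}\mathsf D_j\big)\,(2r+1,2r+1)\,(1,1)\,\big(\prod_{j\in C}\mathsf U_j\big)$. Our word is
\[
\prod_j\mathsf P_{j,1}\mathsf U_j\mathsf U_j\mathsf P_{j,2}\;\cdot\prod_{C\text{ positive}}\mathsf W_C\;\cdot\;\prod_j\mathsf S_j\mathsf S_j'\;\cdot\prod_{C\text{ negative}}\mathsf W_C\;\cdot\;\prod_j\mathsf P_{j,3}\mathsf D_j\mathsf D_j\mathsf P_{j,4}.
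\]
Let $t_{j,a}$ be the position of $\mathsf P_{j,a}$ and $i_C$ the position of the letter $(2r+1,2r+1)$ of $\mathsf W_C$. The following is immediate.
\begin{enumerate}[(W1)]
\item All $h_p$ are non-negative and $h_p(m)=0$. Moreover, $h_{2j-1}\geq1$ on $[t_{j,1},t_{j,3}]$ and $h_{2j}\geq1$ on $[t_{j,2},t_{j,4}-1]$.
\item The $i_C$ are at distance at least $2$ from each other, and $t_{j,2}<i_C<i_C+1<t_{j,3}$. Each $J_p$ contains $i_C+1$ but not $i_C$.
\item If $j\notin C$, the value of $(h_{2j-1},h_{2j})$ at $i_C$ is $(3,2)$ or $(2,3)$. If $j\in C$, it is $(2,1)$ for $C$ positive and $(1,2)$ for $C$ negative.
\item We have $J_{2j}\setminus J_{2j-1}=\{t_{j,1},t_{j,4}\}$.
\end{enumerate}
We use Subsection~\ref{sscyc} with $k_p=|I_p|=|J_p|$. Put
\[
T_j^-=J_{2j-1}\setminus t_{j,3},\qquad T_j^+=J_{2j}\cup t_{j,2}.
\]
Then $T_j^-\subset T_j^+\subset T_{j+1}^-$ and $T_j^+\setminus T_j^-=\{t_{j,1},\dots,t_{j,4}\}$. By Corollary~\ref{nested}, there are simple modules $X$ and $Y$, computable in polynomial time, with
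\[
[X]=[\mathbf I|\mathbf J],\qquad [Y]=\prod_j[T_j^-\cup t_{j,2}\,|\,T_j^-\cup t_{j,3}].
\]

\subsection{Reading off the clauses}
For $a\in[1,4]$, put
\[
m_{j,a}=[I_{2j-1}|T_j^-\cup t_{j,a}]\,[I_{2j}|T_j^+\setminus t_{j,a}].
\]
As $I_{2j-1}\subset I_{2j}$, we have the Pl\"ucker relation $m_{j,1}-m_{j,2}+m_{j,3}-m_{j,4}=0$. Define
\[
s_{j,1}=m_{j,1},\qquad s_{j,0}=m_{j,4},\qquad s_{j,*}=m_{j,2}-m_{j,1}=m_{j,3}-m_{j,4}.
\]

\begin{lemma}\label{read}
For $\xi\in\{0,1,*\}$, the element $s_{j,\xi}$ is non-zero. We have $\eps_{i_C}(s_{j,\xi})=2$ if $j\notin C$, or if $\xi\neq*$ and $z_j=\xi$ makes $C$ true. Otherwise, $\eps_{i_C}(s_{j,\xi})=1$.
\end{lemma}

\begin{proof}
By (W1), all $m_{j,a}$ are non-zero. By (W2), $\eps_{i_C}(m_{j,a})$ is the number of factors of $m_{j,a}$ of positive height at $i_C$. The heights of the two factors at $i_C$ are $(h_{2j-1}-1,h_{2j})$ for $a=1,2$, and $(h_{2j-1},h_{2j}-1)$ for $a=3,4$. Now (W3) gives the claim for $\xi=0,1$. Using the appropriate one of the two expressions for $s_{j,*}$, it also gives the upper bound for $\xi=*$.

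The derivation $\partial=\partial_{t_{j,2},t_{j,3}}$ commutes with $\partial_{i_C,i_C+1}$ and kills $m_{j,4}$. Hence
\[
\partial s_{j,*}=\partial m_{j,3}=\pm[I_{2j-1}|T_j^-\cup t_{j,2}]\,[I_{2j}|T_j^+\setminus t_{j,3}].
\]
This product is non-zero, and its heights at $i_C$ are $(h_{2j-1}-1,h_{2j}-1)$. By (W3), this gives the lower bound for $\xi=*$.
\end{proof}

\subsection{A cube of simple modules}
By a \emph{diamond} we mean a module $D$ with simple top and socle, both isomorphic to some $D_*$, such that $\operatorname{rad}D/\operatorname{soc}D\cong D_0\oplus D_1$, where $D_0$, $D_1$ and $D_*$ are simple and pairwise non-isomorphic.

\begin{proposition}\label{cube}
There are diamonds $D^1,\dots,D^r$ and an exact functor $\Phi$, defined on the subquotients of $D=D^1\boxtimes\dots\boxtimes D^r$, such that:
\begin{enumerate}
\item $\Phi(D)\cong E_YX$;
\item the modules $S_F=\Phi(D^1_{F_1}\boxtimes\dots\boxtimes D^r_{F_r})$, for $F\in\{0,1,*\}^r$, are simple and pairwise non-isomorphic, and $[S_F]=\prod_js_{j,F_j}$;
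\item $\Phi$ sends non-split extensions of two non-isomorphic simple modules to non-split extensions.
\end{enumerate}
\end{proposition}

\begin{proof}
For $\mathbf b\in[1,4]^r$, let $\mathbf K(\mathbf b)$ be the tuple with $K_{2j-1}=T_j^-\cup t_{j,b_j}$ and $K_{2j}=T_j^+\setminus t_{j,b_j}$. These tuples have a common weight $\nu$, whose non-trivial level sets are the $T_j^\pm$. So $\nu$ is rigid and, by Lemma~\ref{columns}(1), there are no other tuples of weight $\nu$.

The product $[\mathbf K(\mathbf b)|\mathbf J]$ is zero unless all $b_j\in\{2,3\}$. In that case it equals $[Y]$. Indeed, $[T_j^-\cup t_{j,2}|J_{2j-1}]$ and $[T_j^+\setminus t_{j,3}|J_{2j}]$ depend only on their rows and columns in $[t_{j,2},t_{j,3}]$, and these agree by (W4). Put $X_0=S(\mathbf O,\mathbf J)$. From \eqref{cop}, we get
\begin{equation}\label{class}
[E_YX_0]=\sum_{\mathbf b\in\{2,3\}^r}[\mathbf O|\mathbf K(\mathbf b)].
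\end{equation}

Next consider $4\times4$ matrices. By Corollary~\ref{nested}, there is a simple module $Z$ of class $[1|3][123|134]$. Put $m_a=[1|a]\,[123|[1,4]\setminus a]$. Then
\[
m_1=[123|234],\qquad m_4=[1|4],\qquad m_2-m_1=m_3-m_4=[13|34]
\]
are classes of distinct simple modules, and only the last of them has $\eps_2=1$. We have $[e_2Z]=m_2+m_3=2[13|34]+m_1+m_4$. By (H1), the module $e_2Z$ has top and socle of class $[13|34]$. Its middle is self-dual with two distinct factors, hence semi-simple. So $e_2Z$ is a diamond. We label the factors of classes $m_1$ and $m_4$ by $1$ and $0$, respectively.

The permutation $\sigma$ of Lemma~\ref{columns} for $\nu$ sends $T_j^-$ to $[1,k_{2j-1}-1]$ and $t_{j,a}$ to $k_{2j-1}-1+a$. Let $Z^j$ and $D^j$ be obtained from $Z$ and $e_2Z$ by adding $k_{2j-1}-1$ to all eigenvalues. The sets of eigenvalues for different $j$ are at distance at least $2$, so (H3) applies. The module $Z^1\circ\dots\circ Z^r$ has the form $S(\mathbf O,\mathbf J')$ with $\mathbf J'$ nested, hence is projective in $\cC$. Applying all $e_{k_{2j-1}+1}$, we see that $D^1\circ\dots\circ D^r$ is projective in $\cC_{\sigma\nu}$. Its class is $\sum_{\mathbf b\in\{2,3\}^r}[\mathbf O|\sigma\mathbf K(\mathbf b)]$.

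Let $\Phi_0$ be induction followed by the inverse of the equivalence $\cC_\nu\to\cC_{\sigma\nu}$. Then $\Phi_0(D)$ and $E_YX_0$ are projective and, by \eqref{class}, have the same class. By (C2), they are isomorphic. Put $\Phi=R_{\mathbf I}\Phi_0$. Then $\Phi(D)\cong E_YR_{\mathbf I}X_0\cong E_YX$, which is (1). Lemmas~\ref{columns}(2) and~\ref{rows}(1) give $[S_F]=\prod_js_{j,F_j}$, and this is non-zero by Lemma~\ref{read}. The remaining claims follow from (H3) and Lemma~\ref{rows}.
\end{proof}

\section{Proof of Theorem~\ref{A}}\label{sA}

\subsection{The functor which tests the clauses}
Put $n_C=2r-|C|+1$ and $k=\sum_Cn_C$. By (H3), the induction product $Q$ of the modules $L(i_C^{n_C})$ is the unique simple module of its content. It has dimension $k!$. Define
\[
\Theta=E_Q\cong\prod_Ce_{i_C}^{(n_C)},\qquad \eps=\sum_C\eps_{i_C}.
\]

\begin{lemma}\label{theta}
Let $S\not\cong S'$ be simple modules.
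\begin{enumerate}
\item We have $\Theta S\neq0$ if and only if $\eps_{i_C}(S)\geq n_C$ for all $C$. In this case $\Theta S$ has simple socle.
\item We have $\Hom(\Theta S',\Theta S)=0$.
\item Let $M$ be a non-split extension of $S$ and $S'$, where $\eps(S')\geq\eps(S)$. If $S'$ is the top of $M$, then $\Hom(\Theta M,\Theta S)=0$. If $S'$ is the socle of $M$, then $\Hom(\Theta S,\Theta M)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work over a cyclotomic quotient large enough to act on the given modules. There $\Theta$ has a biadjoint $\Theta^*$, a summand of $\prod_Cf_{i_C}^{n_C}$. For $C\neq C'$, the functors $e_{i_C}$ and $f_{i_C}$ commute with $e_{i_{C'}}$, so they do not increase $\eps_{i_{C'}}$. It follows that $\tilde e_{i_C}$ preserves $\eps_{i_{C'}}$, which gives the criterion in (1).

By (H1) and (C1), the functor $e_{i_C}$ lowers $\eps$ on composition factors by at least $1$, and $f_{i_C}$ raises it by at most $1$. Equality occurs only for the factors given by $\tilde e_{i_C}$ and $\tilde f_{i_C}$. Therefore
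\begin{equation}\label{drop}
[\Theta^*\Theta S:S']\neq0\quad\text{ implies }\quad\eps(S')<\eps(S).
\end{equation}
A non-zero map $\Theta S'\to\Theta S$ would give, by the two adjunctions, both $\eps(S')<\eps(S)$ and $\eps(S)<\eps(S')$. This proves (2). In (3), the image of a non-zero map $M\to\Theta^*\Theta S$, respectively $\Theta^*\Theta S\to M$, would have $S'$ as a factor, contrary to \eqref{drop}.

It remains to determine the socle. Let $S''\subset\Theta S$ be simple. Then $S$ is a quotient of $\Theta^*S''$, so $\eps(S'')=\eps(S)-k$ and $S''\cong\prod_C\tilde e_{i_C}^{n_C}S$. Comparing the central characters of $S$ and $S''$, we see that the center of $\sH_k$ acts on $\Hom(S'',\Res S)$ by scalars. As $\sH_k$ is free of rank $(\dim Q)^2$ over its center, this $\sH_k$-module is a direct sum of copies of $Q$. Hence
\[
\dim\Hom(S'',\Theta S)=\dim\Hom(S''\boxtimes Q,\Res S)=\dim\Hom(S''\circ Q,S).
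\]
By (H2), $S''$ is a quotient of $S_0\circ Q'$, where $S_0$ is simple, $\eps(S_0)=0$, and $Q'$ is a product of modules $L(i_C)$. The module $Q''=Q'\circ Q$ is simple. We have $E_{Q''}(S_0\circ Q'')\cong S_0$ and $E_{Q''}S\neq0$. So $S$ occurs at most once in $S_0\circ Q''$, and hence at most once in $S''\circ Q$.
\end{proof}

By Lemma~\ref{read} and Proposition~\ref{cube}(2), we have
\[
\eps_{i_C}(S_F)=n_C-1+|\{j\in C: F_j\neq*\text{ and }z_j=F_j\text{ makes $C$ true}\}|.
\]
Consequently,
\begin{equation}\label{good}
\Theta S_F\neq0\iff F\text{ is good},\qquad\qquad F'\subset F\ \Longrightarrow\ \eps(S_{F'})\geq\eps(S_F).
\end{equation}

\subsection{Summands and components}

\begin{proposition}\label{dec}
The module $N=\Theta E_YX$ is a direct sum of $c(\varphi)$ pairwise non-isomorphic indecomposable modules.
\end{proposition}

\begin{proof}
Let $\Xi=\{\bot,0,1,\top\}$ be ordered by $\bot<0<\top$ and $\bot<1<\top$. The submodules of a diamond correspond to the lower sets of $\Xi$. Hence each lower set $A\subset\Xi^r$ defines a submodule of $D$. Applying the exact functor $\Theta\Phi$, we obtain a submodule $N_A\subset N$. The map $A\mapsto N_A$ takes unions to sums and intersections to intersections.

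For $\xi\in\Xi^r$, let $F(\xi)$ be the face obtained by replacing $\bot$ and $\top$ by stars. If $\xi$ is maximal in $A$, then $N_A/N_{A\setminus\xi}\cong\Theta S_{F(\xi)}$. Up to a canonical isomorphism, this subquotient does not depend on $A$. By \eqref{good}, it is non-zero exactly when $\xi$ lies in the set $\Gamma$ of elements with good face. A good face lies in one component of the solution graph, which gives a partition $\Gamma=\Gamma_1\sqcup\dots\sqcup\Gamma_{c(\varphi)}$.

\emph{Step 1: the decomposition.} Let $A_q$ be the lower set generated by $\Gamma_q$. Since $0$ and $1$ are incomparable in $\Xi$, the faces of two comparable elements of $\Xi^r$ have a common vertex. Thus $A_q\cap\Gamma=\Gamma_q$, and so $N=\bigoplus_qN_{A_q}$, with all summands non-zero.

\emph{Step 2: each $N_A$ is stable under $\End(N)$.} Every lower set is a union of intersections of the sets $A(j,a)=\{\xi:\xi_j\leq a\}$, where $a\in\{0,1\}$. So it suffices to show that $\Hom(N_A,N/N_A)=0$ for $A=A(j,a)$.

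By Proposition~\ref{cube}, $N_A$ is filtered by modules $\Theta M$, where $M$ is a non-split extension with socle $S_F$ and top $S_{F'}$. Here $F_j=*$ and $F'$ is the facet of $F$ with $F_j'=a$. The module $N/N_A$ is filtered by modules $\Theta S_G$ with $G_j\neq a$, so $G\neq F'$. If $G\neq F$, then $\Hom(\Theta M,\Theta S_G)=0$ by Lemma~\ref{theta}(2). If $G=F$, the same holds by Lemma~\ref{theta}(3) and \eqref{good}.

In particular, there are no non-zero maps between different $N_{A_q}$.

\emph{Step 3: indecomposability.} Let $\pi\in\End(N)$ be an idempotent. By Step~2, it acts on the subquotient $\Theta S_{F(\xi)}$, for each $\xi\in\Gamma$. By Lemma~\ref{theta}(1), it acts there by a scalar $\pi_\xi\in\{0,1\}$.

Let $\xi,\xi'\in\Gamma$, with $\xi'$ covering $\xi$. Let $A$ be the lower set generated by $\xi'$. Then $N_A/N_{A\setminus\{\xi,\xi'\}}\cong\Theta M$, where $M$ is a non-split extension of the simple modules attached to a face and to one of its facets. By Lemma~\ref{theta}(3) and \eqref{good}, the extension $\Theta M$ does not split. Therefore $\pi_\xi=\pi_{\xi'}$.

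Each $\xi\in\Gamma_q$ is joined to every vertex of $F(\xi)$ by covering relations inside $\Gamma_q$. Applying this also to the edges of the solution graph, we see that $\Gamma_q$ is connected under covering relations. Hence $\pi_\xi$ is constant on $\Gamma_q$, and $\pi$ acts on $N_{A_q}$ as $0$ or $1$. The claim follows.
\end{proof}

\subsection{End of the proof}
Let $B=\prod_C(\tilde f_{i_C}^*)^{n_C}Y$. We claim that
\begin{equation}\label{single}
\Theta E_YX\cong E_BX.
\end{equation}
By \eqref{comp}, the left hand side is the direct sum of the $E_{B'}X$, with multiplicities $[\Res B':Q\boxtimes Y]$. For $B'=B$, this multiplicity is non-zero.

Let $B'$ be any simple module for which both the multiplicity and $E_{B'}X$ are non-zero. By \eqref{cop}, $B'$ is a constituent of some $[\mathbf K|\mathbf J]$, which is the class of a module. The weight of $\mathbf K$ is the sum of the weight of $\mathbf J$ and the content of $B'$. By (W2), exactly $n_C$ members of $\mathbf K$ contain $i_C$. Therefore $\eps_{i_C}^*(B')\leq n_C$, for all $C$. By (H2), the non-zero module $\prod_Ce_{i_C}^{*(n_C)}B'$ is simple and equals $\prod_C(\tilde e_{i_C}^*)^{n_C}B'$. It has $Y$ as a factor. So $B'\cong B$ and the multiplicity is $1$, proving \eqref{single}.

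The numbers $m$ and $\ell$, and the ranks of the Hecke algebras acting on $X$ and $B$, are polynomial in the size of $\varphi$. Both modules are computable in polynomial time. Theorem~\ref{A} follows from Proposition~\ref{dec}, \eqref{single} and Proposition~\ref{transfer}.\qed

\section{$\mathbf{KM}$ vs $\mathbf{KMM}$}\label{sB}

In this section $\fg$ is arbitrary and we prove Theorem~\ref{B}.

\subsection{Translated simple modules via Soergel bimodules}\label{ssS}
Let $B_w$, for $w\in W$, be the indecomposable self-dual Soergel bimodules over $\mathbb R$. For a Soergel bimodule $B$, let $H_y(B)$ be the graded space of all morphisms $B_y\to B$ modulo those in the radical. This is the multiplicity space of $B_y$ in $B$. By \cite{So}, the space
\[
\Hom(P_z,\theta_xL_y)\cong\Hom(\theta_{x^{-1}}P_z,L_y)
\]
is dual to the complexification of $H_y(B_zB_{x^{-1}})$, functorially in $B_z$. Therefore
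\[
M=\bigoplus_{z\in W}H_y(B_zB_{x^{-1}}),
\]
with the action of all morphisms between the $B_z$, is a real form of the graded dual of $\theta_xL_y$.

Each $B_w$ carries an intersection form, and these induce non-degenerate forms on tensor products. Write $f^\dagger$ for the adjoint of a morphism $f$. The degree zero component of $f^\dagger g$ is a scalar $(f,g)$, which defines a non-degenerate symmetric form on $H_y(B_zB_w)$. Let $\eta$ be the operator of multiplication by a fixed dominant regular weight placed between $B_z$ and $B_w$. We use the following theorem of Elias and Williamson \cite{EW}: for all $i\geq0$, the map $\eta^i:H_y^{-i}(B_zB_w)\to H_y^i(B_zB_w)$ is bijective, and the form $(f,\eta^ig)$ is definite on the \emph{primitive subspace} $H_y^{-i}(B_zB_w)\cap\ker\eta^{i+1}$.

\subsection{Proof of Theorem~\ref{B}}
Let $\mathcal E$ be the algebra of degree zero endomorphisms of $M$. The adjoint of the action of $\phi:B_z\to B_{z'}$ on $M$ is the action of $\phi^\dagger$. Hence $\mathcal E$ is closed under taking adjoints. The operator $\eta$ comes from endomorphisms of the $B_z$, so it commutes with $\mathcal E$. Therefore $\mathcal E$ preserves each primitive subspace, and it acts faithfully on their sum.

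Let $0\neq\psi\in\mathcal E$ and choose a primitive subspace on which $\psi$ is non-zero. There $\psi^\dagger$ is the adjoint of $\psi$ for a definite form, so $\psi^\dagger\psi$ is not nilpotent. Thus $\psi$ is not in the radical of $\mathcal E$. This proves semi-simplicity.

The algebra $\End(\theta_xL_y)$ is non-negatively graded by \cite[Lemma~5.1]{KMM}. It follows that
\begin{equation}\label{KMdim}
\mathbf{KM}(x,y)\iff\dim\hom(\theta_xL_y,\theta_xL_y)\leq1.
\end{equation}
In type $A$, the space in \eqref{KMdim} is isomorphic to $\hom(\theta_dL_y,L_y\langle\mathbf a(d)\rangle)$, see the proof of \cite[Proposition~5.4]{KMM}. So $\mathbf{KM}(x,y)$ is equivalent to $\mathbf{KMM}(d,y)$. Finally, $\hom(\theta_d,\theta_e\langle\mathbf a(d)\rangle)$ has dimension one, and its evaluation at $L_y$ is non-zero whenever $\theta_dL_y\neq0$, see \cite[\S~2.2]{KMM}. Hence $\mathbf{KMM}(d,y)$ is equivalent to $\mathbf K(d,y,\mathbf a(d))$.\qed

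\section{Complexity and Kazhdan-Lusztig combinatorics}

\subsection{The upper bound}

\begin{lemma}\label{upper}
Given $x,y\in S_n$, the dimension of $\hom(\theta_xL_y,\theta_xL_y)$ can be computed in polynomial space.
\end{lemma}

\begin{proof}
Over $\mathbb Q$, one can compute products, powers up to the size of the matrix, kernels, images and solutions of linear systems in space polylogarithmic in the size of the input, see \cite{BGH}. So polynomial space suffices for a bounded number of rounds of such operations on data of size $2^{n^{O(1)}}$, the intermediate results being recomputed on demand. We check that a bounded number of rounds is enough.

Let $\mathsf C$ be the coinvariant algebra of $S_n$ over $\mathbb Q$. For each $w$, fix a reduced word of $w$ and consider the corresponding Bott-Samelson $\mathsf C$-bimodule. It is the quotient of a polynomial ring in $O(n^3)$ variables by an explicit homogeneous ideal, and it vanishes in polynomial degrees above $n^2$. So it is obtained by linear algebra of the allowed size.

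Compute its algebra $\mathcal A$ of degree zero endomorphisms and the radical of $\mathcal A$, which is the kernel of the trace form. Let $\chi$ be the character by which $\mathcal A$ acts on the one-dimensional component of lowest degree. Find $b\in\mathcal A$ with $\chi(b)=1$ and $ab-\chi(a)b\in\operatorname{rad}\mathcal A$, for all $a\in\mathcal A$. Modulo the radical, $b$ is the primitive idempotent belonging to $\chi$. By Fitting's lemma, the stable image of the powers of $b$ is the indecomposable summand indexed by $w$.

From these summands we compute the Soergel modules, their tensor products with the bimodule for $x^{-1}$, and all morphisms between these modules. The radical in the definition of $H_y$ is the kernel of the pairing $(f,g)\mapsto\operatorname{tr}(gf)$ with morphisms in the opposite direction. This yields a rational form of the module $M$ of Subsection~\ref{ssS}. Its degree zero endomorphisms are the solutions of one more linear system.
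\end{proof}

\subsection{Proof of Theorem~\ref{C}}
By \cite{GKMP}, it is $\PSPACE$-hard to decide whether the solution graph of a satisfiable formula in conjunctive normal form is connected. Theorem~\ref{A} reduces this problem to $\mathbf{KM}$. By \eqref{KMdim} and Lemma~\ref{upper}, $\mathbf{KM}$ lies in $\PSPACE$. The involution in the right cell of $x$ is computed by the Robinson-Schensted correspondence, so the other claims follow from Theorem~\ref{B}.\qed

\subsection{Proof of Corollary~\ref{D}}
Recall that $\mathsf{GapP}$ is the class of differences of $\#\mathsf P$ functions. It is closed under sums of exponential length and products of polynomial length, see \cite{FFK}. Let $H_w$ be the standard basis of the Hecke algebra of $S_n$ and write $\overline{H_y}=\sum_xr_{x,y}H_x$. Expanding along reduced words shows that the coefficients of the $r_{x,y}$, and of the structure constants of the standard basis, are in $\mathsf{GapP}$.

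For $x<w$, the polynomial $p_{x,w}$ is the part of positive degree of $\sum_{x<y\leq w}r_{x,y}\overline{p_{y,w}}$. Iterating, each coefficient of $p_{x,w}$ becomes a sum, over Bruhat chains labelled by degrees, of products of coefficients of the $r_{x,y}$. These chains have length at most $\binom n2$. So the coefficients of the $p_{x,w}$ are in $\mathsf{GapP}$. The same holds for the inverse matrix, which is an alternating sum over chains, and hence for the $h_{x,y,z}$.

Each sum, maximum or quantifier in a Kazhdan-Lusztig formula costs at most one further level of the counting hierarchy. So any such formula can be evaluated in polynomial time with an oracle in $\mathsf{CH}$. A formula for the quantity in (1) would decide $\mathbf{KM}(x,y)$. One for (2) or (3) would decide $\mathbf{KMM}(d,y)$ or $\mathbf K(d,y,\mathbf a(d))$. By \cite[\S~9.3]{KMM}, $\mathbf{KMM}(d,y)$ holds if and only if one explicitly given multiplicity as in (4) is at most $1$. In each case, Theorem~\ref{C} gives $\PSPACE\subset\mathsf{CH}$.\qed

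\end{document}
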